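\documentclass[twoside,10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcommand{\NN}{{\mathbb N}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Jac}{Jac}

\newtheorem*{theo}{\sc Theorem \thesubsection}
\newtheorem*{prop}{\sc Proposition \thesubsection}
\newtheorem*{lemm}{\sc Lemma \thesubsection}
\newtheorem*{coro}{\sc Corollary}
\theoremstyle{definition}
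\newtheorem*{defi}{\sc Definition}
\theoremstyle{remark}
\newtheorem{rema}{\sc Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Analytic flows and diffeomorphisms with simple Lebesgue spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for a family of flows to contain elements with Lebesgue spectrum of any prescribed multiplicity. It rests on the possibility of concentrating the spectral measure of one observable while hardly changing those of finitely many others. We verify it for analytic reparametrizations of linear flows on $\TT^d$, $d\geq3$. This yields real-analytic volume preserving flows and diffeomorphisms with simple Lebesgue spectrum, and solves the problem of Banach and Rokhlin in the analytic category.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}\label{main}
In the classical examples of conservative systems with Lebesgue spectrum, such as K-systems or horocycle flows, the spectral multiplicity is infinite. Banach's problem, in the form given to it by Rokhlin \cite{Ro}, asks whether the multiplicity can be one, or at least finite. For a transformation $T$, simple Lebesgue spectrum means that the iterates $f\circ T^n$, $n\in\ZZ$, of a single function form an orthonormal basis of the space $L^2_0$ of functions with zero mean. For a flow, it means that the action on $L^2_0$ is unitarily equivalent to multiplication by $e^{2\pi it\lambda}$ on $L^2(\RR,d\lambda)$. We show that both occur in analytic dynamics.

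\begin{theo}
For every $d\geq3$, the torus $\TT^d$ carries a real-analytic flow and a real-analytic diffeomorphism that preserve the Haar measure and have simple Lebesgue spectrum. The same is true for Lebesgue spectrum of any given multiplicity.
\end{theo}

Flows with simple Lebesgue spectrum were obtained in a measure theoretic setting by Prikhod'ko \cite{Pr}, by a rank one construction. A recent preprint of OpenAI \cite{O} constructs a volume preserving diffeomorphism of $\TT^3$ of class $C^\infty$ with simple Lebesgue spectrum. The analytic examples of zero entropy in \cite{FFK,AFK} have Lebesgue spectrum of infinite multiplicity. To our knowledge, no analytic system and no smooth flow was known to have Lebesgue spectrum of finite multiplicity.

Our examples are reparametrizations of minimal linear flows, and time one maps of such reparametrizations. They are obtained by checking an abstract criterion on a family of flows all of whose orbits are closed.

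\subsection{Selective concentration and Lebesgue spectra.}\label{crit}
Let $\cX$ be a completely metrizable space and $H$ a separable real Hilbert space. Suppose that to each $T\in\cX$ are attached a one parameter group $U_T$ of orthogonal operators of $H$ and an invariant unit vector $\one_T$, and that $U^t_TF$ and $\one_T$ are continuous in $(T,t,F)$. Spectral notions refer to the complexification of $H$.

We write $e(t)=e^{2\pi it}$. For $f=(f_1,\dots,f_m)\in H^m$, let $\sigma^T_f$ be the matrix valued measure given by
$$\langle U_T^tf_i,f_j\rangle=\int_\RR e(t\lambda)\,d(\sigma_f^T)_{ij}(\lambda),$$
and let $Z_T(f)$ be the closed span of the vectors $U^t_Tf_i$. The norm of a matrix valued measure is its total variation for the trace norm. We say that $f$ \emph{lives on} $S\subset\RR$ if $\sigma^T_f(\RR\setminus S)=0$. A \emph{band} is a set $\Delta=\{a<|\lambda|<b\}$ with $0<a<b<\infty$.

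\begin{defi}[Selective concentration]
A set $\cP\subset\cX$ \emph{allows selective concentration} if the following conditions hold.
\begin{enumerate}
\item[(i)] For $T\in\cP$, the spectrum of $U_T$ is absolutely continuous on the orthogonal complement of the invariant vectors.
\item[(ii)] Let $T\in\cP$, let $f\in H^m$ live on a band, and let $g\in H$ and $\eps>0$. There are $T'\in\cP$ arbitrarily close to $T$ such that $\|\sigma^{T'}_f-\sigma^T_f\|<\eps$, the group $U_{T'}$ has Lebesgue spectrum of infinite multiplicity over $\{|\lambda|>\eps\}$, and the projection of $g$ on the $U_{T'}$-invariant vectors is $\eps$-close to $\RR\one_{T'}$.
\item[(iii)] For every band $\Delta$ and all $m,M\geq1$ there is $\kappa>0$ with the following property. Let $T\in\cP$, and let $f\in H^m$ and $g\in H$ live on $\Delta$, with $\|f\|\leq M$, $\|g\|\geq1/M$ and $g\perp Z_T(f)$. Then for every $\eps>0$ and every neighborhood $\cU$ of $T$, there are $T'\in\cP\cap\cU$ and a symmetric open set $E\subset\RR$ of Lebesgue measure $|E|<\eps$ such that
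$$\sigma_g^{T'}(E)\geq\kappa+M\|\sigma^{T'}_f-\sigma^T_f\|.$$
\end{enumerate}
\end{defi}

\begin{theo}[Criterion for Lebesgue spectrum of given multiplicity]
Assume that a dense subset $\cP$ of $\cX$ allows selective concentration. Let $\fn:\RR\to\{1,2,\dots,\infty\}$ be even and measurable. Then, for a dense set of $T\in\cX$, the restriction of $U_T$ to $\one_T^\perp$ has Lebesgue maximal spectral type and multiplicity function $\fn$. The same holds for the single operator $U^1_T$ and any even measurable $\fn:\RR/\ZZ\to\{1,2,\dots,\infty\}$.
\end{theo}

\begin{rema}
Condition (iii) is the essential one. A definite part of the spectral mass of $g$ is moved to a very small set, and the damage done to $\sigma_f$ is an arbitrarily small fraction of the mass moved. By repetition, what $f$ does not generate of $g$ ends up on a set of frequencies where $f$ has almost no mass. There it can be incorporated into $f$ at almost no cost.
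\end{rema}

\begin{rema}
Since $H$ is real, every multiplicity function is even. The theorem thus realizes all the possible ones.
\end{rema}

\subsection{Spectra of reparametrized linear flows.}\label{repa}
For $\alpha\in\RR^d\setminus\{0\}$ and a positive function $\phi$ on $\TT^d$, let $T^t_{\alpha,\phi}$ be the flow of the vector field $\alpha/\phi$. It preserves the measure $\phi\,dz$. Kolmogorov \cite{Ko} asked which spectra such flows can have when $\phi$ is analytic, and knew that they are linearizable when $\alpha$ is Diophantine. He also suggested that discrete spectrum and Lebesgue spectrum of infinite multiplicity might be the only possibilities, or the only typical ones, for ergodic analytic systems.

On $\TT^2$, Liouvillean vectors give rise to analytic examples with continuous spectrum \cite{Sh} and with mixed spectrum \cite{FKW}. However, Katok \cite{Ka} proved that in this dimension a sufficiently smooth reparametrization of a minimal linear flow has singular spectrum and is not mixing.

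\medskip
\noindent{\sl Higher dimensions.} Building on an example of Yoccoz \cite{Y}, Fayad \cite{F1} found mixing analytic reparametrizations on $\TT^3$. In \cite{F2} he constructed mixing $C^\infty$ reparametrizations with purely singular spectrum, and pointed out that the type and the multiplicity of the spectrum were unknown for the earlier examples (see also \cite{FK}). Abdedou, Fayad and Kessi \cite{AFK} then obtained an analytic reparametrization on $\TT^5$ with Lebesgue spectrum of infinite multiplicity.

From now on in this introduction, $\cX$ is the set of pairs $(\alpha,\phi)$ where $\alpha\in\RR^d\setminus\{0\}$ and $\phi$ is a $\ZZ^d$-periodic entire function, real and positive on $\RR^d$. Functions carry the topology of uniform convergence on compact subsets of $\CC^d$. Our main result is the following.

\begin{theo}
Let $d\geq3$ and let $\fn:\RR\to\{1,2,\dots,\infty\}$ be even and measurable. For a dense set of $(\alpha,\phi)\in\cX$, the flow $T^t_{\alpha,\phi}$ has, on $L^2_0(\TT^d,\phi\,dz)$, Lebesgue maximal spectral type and multiplicity function $\fn$. The same holds for the time one map $T^1_{\alpha,\phi}$ and any even measurable $\fn:\RR/\ZZ\to\{1,2,\dots,\infty\}$.
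\end{theo}

By Katok's theorem, the restriction $d\geq3$ is necessary. The flows above are mixing. In particular the coordinates of $\alpha$ are rationally independent, and the flows are minimal and uniquely ergodic. The two assertions concern different pairs $(\alpha,\phi)$, since the time one map of a flow with Lebesgue spectrum has infinite multiplicity.

To deduce Theorem \ref{main}, normalize $\phi$ to have integral one, let $\phi_j$ be its integral with respect to $z_{j+1},\dots,z_d$, and put $\phi_0=1$. The map with components
$$\int_0^{z_j}\frac{\phi_j(z_1,\dots,z_{j-1},r)}{\phi_{j-1}(z_1,\dots,z_{j-1})}\,dr,\qquad 1\leq j\leq d,$$
is an analytic diffeomorphism of $\TT^d$ that sends $\phi\,dz$ to the Haar measure. It suffices to conjugate by it. Taking $\fn=1$ we get in particular

\begin{coro}
For $d\geq3$ there are a real-analytic volume preserving diffeomorphism $T$ of $\TT^d$ and a function $f$ such that $(f\circ T^n)_{n\in\ZZ}$ is an orthonormal basis of $L^2_0(\TT^d)$.
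\end{coro}

\noindent{\sl Origin of the method.} Successive periodic approximations go back to Anosov and Katok \cite{AK}, and the use of one transverse direction after another to \cite{Y,F1}. The closest work is \cite{O}, with which our proof shares its general scheme. There, too, one passes from an integrable system to the next by a slow drift, analyzed by stationary phase, while a spare coordinate spreads the spectrum. A distinguished vector is renormalized to have an exact spectral density, and small gains are accumulated at a cost of higher order.

The gain is obtained differently here. In \cite{O}, harmonics are separated by adding a large integer to the lift of a twist, which has no counterpart for a flow, and are then marked by weak signals built with a prime sieve. We first make the harmonics of $f$ and $g$ nearly independent Gaussian variables, using random phases in the spirit of Ornstein's spacers \cite{Or}. (Central limit theorems of this kind have served to prove singularity of spectra, see \cite{Ab}.) A definite part of $g$ is then carried by harmonics $k$ such that $f$ is very small on all the multiples of $k$. A second perturbation uses phases in $k^{-1}\ZZ/\ZZ$, which are invisible to these multiples and to no other harmonic. All perturbations are trigonometric polynomials whose size is chosen last, and this gives analyticity. No result of \cite{O} is used.

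\medskip
Section \ref{S2} contains the proof of the criterion. In Section \ref{S3} we verify its hypotheses and obtain Theorem \ref{repa}.

\section{Selective concentration}\label{S2}

This section proves Theorem \ref{crit}. In it, all sets of frequencies are symmetric and all multipliers satisfy $p(-\lambda)=\overline{p(\lambda)}$. Thus the operator $p(U)$, given by the functional calculus in the variable $\lambda$, preserves $H$. We write $U,U',\sigma,\sigma'$ for $U_T,U_{T'},\sigma^T,\sigma^{T'}$.

We use two standard facts. First, by the Cauchy--Schwarz inequality,
\begin{equation}\label{lip}
\|\sigma_f-\sigma_{\tilde f}\|\leq(\|f\|+\|\tilde f\|)\,\|f-\tilde f\|.
\end{equation}
Second, $\sigma^T_F$ is weakly continuous in $(T,F)$, and $p(U_T)F$ is continuous in $(T,F)$ for $p\in C_c(\RR)$. In particular, for an open set $E$, the norm $\|1_{\RR\setminus E}(U_T)F\|$ is upper semicontinuous in $(T,F)$.

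\subsection{}\label{conc}
We begin by iterating (iii). For $p=(p_1,\dots,p_m)$ we write $p(U)f=\sum_ip_i(U)f_i$.

\begin{prop}
Let $T\in\cP$ and let $S_1,\dots,S_m$ be open subsets of a band $\Delta$. Suppose that $f_i$ lives on $S_i$ and that $g$ lives on $\Delta$. For every $\eps>0$ there are $T'\in\cP$ arbitrarily close to $T$, an open set $E$ with $|E|<\eps$, and $p_i\in C_c(S_i)$, such that
\begin{equation}\label{goal}
\|\sigma'_f-\sigma_f\|<\eps,\qquad \big\|1_{\RR\setminus E}(U')\big(g-p(U')f\big)\big\|<\eps.
\end{equation}
\end{prop}

\begin{proof}
Take $M>\max\big(1,\|f\|,2/\eps,(\|g\|^2+1)/\eps\big)$ and let $\kappa\in(0,1)$ be given by (iii). Let $0<\delta<\eps/4$ be a number to be fixed in terms of $\kappa$, $M$ and $\|g\|$. Let $\cU$ be an open neighborhood of $T$, as small as we wish, on which
$$\|1_{\RR\setminus\Delta}(U')g\|<\delta,\qquad \sum_i\|1_{\RR\setminus S_i}(U')f_i\|^2<\delta^2.$$
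Consider all triples $(T',E,p)$ with $T'\in\cP\cap\cU$, $E$ open, $|E|<\eps$ and $p_i\in C_c(S_i)$. The \emph{cost} of such a triple is
$$\|1_{\RR\setminus E}(U')h\|^2+M\|\sigma'_f-\sigma_f\|,\qquad\text{where } h=g-p(U')f.$$
Choose a triple whose cost exceeds the infimum by less than $\kappa/2$. Comparison with $(T,\emptyset,0)$ shows that its cost is at most $\|g\|^2+1$. Hence the first inequality of \eqref{goal} holds.

Put $\tilde f_i=1_{S_i}(U')f_i$. Let $\tilde g$ be the component of $1_{\Delta\setminus E}(U')h$ orthogonal to $Z_{T'}(\tilde f)$. It lives on $\Delta\setminus E$, and $\|\tilde g\|\leq\|1_{\RR\setminus E}(U')h\|$. The other component is $\delta$-close to $\tilde p(U')f$ for some $\tilde p_i\in C_c(S_i)$. Since $p(U')f$ lives on $\Delta$, we get, with $h_0=1_E(U')h$,
\begin{equation}\label{dec}
\big\|g-(p+\tilde p)(U')f-h_0-\tilde g\big\|<2\delta.
\end{equation}
If $\|\tilde g\|<\eps/2$, the triple $(T',E,p+\tilde p)$ satisfies \eqref{goal} and we are done.

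Otherwise (iii) applies to $T'$, $\tilde f$ and $\tilde g$. It gives $T''\in\cP\cap\cU$ and an open set $E'$ with $|E|+|E'|<\eps$ and
$$\sigma''_{\tilde g}(E')\geq\kappa+M\|\sigma''_{\tilde f}-\sigma'_{\tilde f}\|.$$
We take $T''$ so close to $T'$ that $\|1_{\RR\setminus E}(U'')h_0\|<\delta$, and that $(p+\tilde p)(U'')f$ is $\delta$-close to $(p+\tilde p)(U')f$. By \eqref{dec} and \eqref{lip}, the cost of $(T'',E\cup E',p+\tilde p)$ is at most
$$\big(\|1_{\RR\setminus E'}(U'')\tilde g\|+4\delta\big)^2+M\big(\|\sigma'_f-\sigma_f\|+\|\sigma''_{\tilde f}-\sigma'_{\tilde f}\|+4\delta\|f\|\big).$$
Since $\|1_{\RR\setminus E'}(U'')\tilde g\|^2=\|\tilde g\|^2-\sigma''_{\tilde g}(E')$, this is at most
$$\|\tilde g\|^2+M\|\sigma'_f-\sigma_f\|-\kappa+O(\delta),$$
with a constant that depends only on $M$ and $\|g\|$. For $\delta$ small, the cost has dropped by more than $\kappa/2$, which is impossible.
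\end{proof}

\subsection{}\label{norm}
Suppose that $U$ has Lebesgue spectrum of infinite multiplicity over a band $\Delta$. We identify the vectors living on $\Delta$ with the square integrable maps $F:\Delta\to\ell^2(\NN,\CC)$ such that $F(-\lambda)=\overline{F(\lambda)}$, so that $U^t$ is the multiplication by $e(t\lambda)$. If $f$ lives on $\Delta$, the density of $\sigma_f$ is the Gram matrix of the $f_i(\lambda)$. The space $Z_T(f)$ consists of the maps $F$ such that $F(\lambda)$ lies almost everywhere in the span of the $f_i(\lambda)$.

\begin{lemm}
In this situation, let $\rho=\diag(\rho_1,\dots,\rho_m)$, where the $\rho_i\geq0$ are even, integrable and zero outside $\Delta$. There is $f'\in H^m$ such that
$$\sigma_{f'}=\rho\,d\lambda,\qquad\|f'-f\|^2\leq2\|\sigma_f-\rho\,d\lambda\|,$$
and such that $f_i(\lambda)$ is in the span of the $f'_j(\lambda)$ whenever $\rho_i(\lambda)>0$.
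\end{lemm}

\begin{proof}
For $\lambda>0$, let $\mathcal I=\{i:\rho_i(\lambda)>0\}$. Let $A:\CC^{\mathcal I}\to\ell^2$ be the operator with columns $f_i(\lambda)$, $i\in\mathcal I$. Write $A=V(A^*A)^{1/2}$, with an isometry $V$ chosen measurably in $\lambda$. For $i\in\mathcal I$ let $f'_i(\lambda)$ be the $i$-th column of $V$ multiplied by $\rho_i(\lambda)^{1/2}$, and put $f'_i(\lambda)=0$ for the other $i$. Extend to $\lambda<0$ by symmetry.

Only the bound on $f'-f$ needs to be checked. The inequality of Powers and St\o rmer \cite{PS} states that $\|X^{1/2}-Y^{1/2}\|_{HS}^2\leq\|X-Y\|_{\rm tr}$ for nonnegative matrices $X,Y$. It bounds $\sum_{i\in\mathcal I}\|f'_i(\lambda)-f_i(\lambda)\|^2$ by the trace norm of the difference between $\rho(\lambda)$ and the Gram matrix. The sum $\sum_{i\notin\mathcal I}\|f_i(\lambda)\|^2$ is the trace of a diagonal block of this difference, up to sign, and obeys the same bound. Integrate in $\lambda$.
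\end{proof}

\subsection{}\label{frames}
We treat the two cases of Theorem \ref{crit} together. Let $(G,\Gamma)$ be $(\RR,\{0\})$ or $(\ZZ,\ZZ)$, and let $\pi:\RR\to\RR/\Gamma$ be the projection. Let $Z^G_T(f)$ be the closed span of the $U^t_Tf_i$ for $t\in G$.

A \emph{frame} for $T\in\cP$ is a family $f\in H^m$ with $\sigma_f=\diag(\rho_1,\dots,\rho_m)\,d\lambda$, such that each set $S_i=\{\rho_i>0\}$ lies in a band and $\pi$ is injective on $S_i$. Some $f_i$ may be zero. The \emph{profile} of the frame is the family of densities $r_i=\pi_*\rho_i$ on $\RR/\Gamma$. By injectivity, a frame satisfies $Z^G_T(f)=Z_T(f)$.

\begin{lemm}
Let $f$ be a frame for $T\in\cP$ with profile $(r_i)$. Let $\cU$ be a neighborhood of $T$ and $\eps>0$.
\begin{enumerate}
\item[(a)] Let $A_1,\dots,A_m$ be measurable subsets of the projection of a band, and let $g\in H$. There are $c>0$, $T'\in\cP\cap\cU$ and a frame $f'$ for $T'$ with profile $(r_i+c1_{A_i})$, such that $\|f'-f\|<\eps$ and the projection of $g$ on the $U'$-invariant vectors is $\eps$-close to $\RR\one_{T'}$.
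\item[(b)] Let $O$ be an open subset of a band, such that $\pi$ is injective on $O$ and $r_1>0$ almost everywhere on $\pi(O)$. Let $g$ live on $O$. There are $T'\in\cP\cap\cU$ and a frame $f'$ for $T'$ with profile $(r_i)$, such that $\|f'-f\|<\eps$ and $\dist(g,Z^G_{T'}(f'))<\eps$.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) Enlarge each $S_i$ to a set $S'_i$ that lies in a band $\Delta$ and projects injectively onto $\pi(S_i)\cup A_i$, modulo null sets. When $\Gamma=\ZZ$, we take the new points in $\{1<|\lambda|<3/2\}$. Let $\rho'_i=1_{S'_i}\cdot(r_i+c1_{A_i})\circ\pi$, so that $\|\rho'_i-\rho_i\|_{L^1}=c|A_i|$. Take $c$ small, obtain $T'$ from (ii) with a small tolerance, and apply Lemma \ref{norm} to $1_\Delta(U')f$ and $\rho'$.

(b) Let $\delta>0$, and denote by $o(1)$ any quantity that tends to zero with $\delta$. Choose a band $\Delta\supset O$ and open sets $S_i\subset S_i^+\subset\Delta$ with $|S_i^+\setminus S_i|<\delta$. Apply Proposition \ref{conc} with the sets $S_i^+$ and tolerance $\delta$. Then perturb once more, by applying (ii) to the part of $f$ that lives on $\Delta$. By \eqref{lip} and semicontinuity, we obtain $T'\in\cP\cap\cU$, with Lebesgue spectrum of infinite multiplicity over $\Delta$, a set $E$ with $|E|<\delta$, and $p_i\in C_c(S_i^+)$, such that $\|\sigma'_f-\sigma_f\|=o(1)$ and
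\begin{equation}\label{two}
\|1_{\RR\setminus E}(U')(g-p(U')f)\|<\delta,\qquad\|1_{\RR\setminus O}(U')g\|<\delta.
\end{equation}
Put
$$E'=O\cap\Big(E\cup\bigcup_i(S_i^+\setminus S_i)\Big),\qquad S'_1=\big(S_1\setminus(E'+\Gamma)\big)\cup E'.$$
Then $|E'|\leq(m+1)\delta$, and $S_1'$ projects injectively onto $\pi(S_1)$ modulo a null set. Let $\rho'_1=1_{S'_1}\cdot r_1\circ\pi$, and $\rho'_i=\rho_i$ for $i>1$. The profile is unchanged, and
$$\|\rho'_1-\rho_1\|_{L^1}\leq2\int_{\pi(E')}r_1=o(1).$$
Lemma \ref{norm}, applied to $1_\Delta(U')f$ and $\rho'$, gives a frame $f'$ with $\|f'-f\|=o(1)$.

For $\lambda\in E'$ we have $f'_1(\lambda)\neq0$. For these $\lambda$, we apply to all the $f'_i(\lambda)$ a unitary map of $\ell^2$, chosen measurably and compatibly with the symmetry, after which $g(\lambda)\in\CC f'_1(\lambda)$. This preserves $\sigma'_{f'}$, and it changes $f'$ by at most $2(\sum_i\int_{E'}\rho_i')^{1/2}=o(1)$. We now have $1_{E'}(U')g\in Z_{T'}(f')$.

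Next, let $\lambda\in O\setminus E'$ and suppose that $p_i(\lambda)\neq0$. Then $\lambda\in S_i$. Moreover $\lambda\notin E'+\Gamma$, because $\pi$ is injective on $O$. Hence $\rho'_i(\lambda)>0$, and $f_i(\lambda)$ lies in the span of the $f'_j(\lambda)$. It follows that $1_{O\setminus E'}(U')p(U')f\in Z_{T'}(f')$. By \eqref{two}, the distance from $g$ to $Z_{T'}(f')=Z^G_{T'}(f')$ is less than $2\delta$.
\end{proof}

\subsection{}{\sl Proof of Theorem \ref{crit}.}
We regard frames as finitely supported elements of $\ell^2(\NN;H)$, and fix a complete metric on $\cX\times\ell^2(\NN;H)$. Let $(g_l)_{l\geq1}$ be a sequence that is dense in $H$, and let $\Delta_l=\{1/l<|\lambda|<l+1\}$. Start from any $T_0\in\cP$, the frame $f^0=0$, and any closed neighborhood $\cN_0$ of $(T_0,f^0)$.

We construct $T_l\in\cP$, frames $f^l$ for $T_l$ with profiles $(r^l_i)$, and closed neighborhoods $\cN_l\subset\cN_{l-1}$ of $(T_l,f^l)$, of diameter less than $1/l$, such that:
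\begin{enumerate}
\item[(P1)] $r_i^l\geq r_i^{l-1}$, $r^l_i=0$ outside $\{\fn\geq i\}$, and $r_i^l>0$ almost everywhere on $\{\fn\geq i\}\cap\pi(\Delta_l)$ for $i\leq l$;
\item[(P2)] $\dist\big(g_l,Z^G_T(f)+\RR\one_T\big)<1/l$ for all $(T,f)\in\cN_l$.
\end{enumerate}
Step $l$ consists of finitely many applications of Lemma \ref{frames}. Each moves the current pair $(T,f)$ as little as we wish. The functions $\dist(h,Z^G_T(f))$, $\dist(h,\RR\one_T)$ and $\|1_{\RR\setminus O}(U_T)h\|$, for $O$ open, are upper semicontinuous in $(T,f)$. We can therefore preserve any strict upper bound on them, once it is obtained.

We first apply (a) to obtain (P1) and to bring the invariant part of $g_l$ within $1/(4l)$ of $\RR\one_T$. By (i), there are then vectors $h_1,\dots,h_\nu$ with
$$\dist\Big(g_l-\sum_jh_j,\ \RR\one_T\Big)<\frac1{2l},$$
where $h_j$ lives on $O_j=J_j\cup-J_j$ and $J_j$ is an open interval whose closure lies in $(0,\infty)\setminus\frac12\ZZ$. Note that $\pi$ is injective on $O_j$. We keep $\|1_{\RR\setminus O_j}(U_T)h_j\|<1/(4l\nu)$ for the rest of the step.

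We apply (a) again to make $r_1$ positive on all the sets $\pi(O_j)$. This respects (P1), since $\fn\geq1$. Then, for $j=1,\dots,\nu$ in turn, we apply (b) to $1_{O_j}(U_T)h_j$ and obtain $\dist(h_j,Z^G_T(f))<1/(2l\nu)$. The final pair $(T_l,f^l)$ satisfies the inequality in (P2), and so does a small closed neighborhood $\cN_l$ of it.

Let $(T,f)$ be the common point of the $\cN_l$, and let $r_i=\lim_lr_i^l$. By continuity and monotone convergence, $r_i$ is integrable and
$$\langle U^t_Tf_i,f_j\rangle=\delta_{ij}\int_{\RR/\Gamma}e(t\lambda)r_i(\lambda)\,d\lambda,\qquad t\in G.$$
By (P1), $\{r_i>0\}=\{\fn\geq i\}$ modulo a null set. The $G$-cyclic spaces of the $f_i$ are thus orthogonal to each other and to $\one_T$, and the $i$-th one has the spectral type of Lebesgue measure on $\{\fn\geq i\}$. By (P2) they span $\one_T^\perp$. Since $\cP$ is dense and $T_0$ and $\cN_0$ were arbitrary, the theorem follows. \qed

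\section{Application: analytic reparametrizations with Lebesgue spectrum}\label{S3}

We now prove Theorem \ref{repa}. The space $\cX$ is that of \S\ref{repa}. It is open in a Fr\'echet space, hence completely metrizable. We identify $(\alpha,\phi)$ with its flow $T$, and set
$$H=L^2(\TT^d,dz;\RR),\qquad U^t_TF=(\Jac T^t)^{1/2}\,F\circ T^t,\qquad\one_T=\sqrt\phi/\|\sqrt\phi\|.$$
Since $\Jac T^t=\phi/\phi\circ T^t$, division by $\sqrt\phi$ conjugates $U_T$ to the usual action on $L^2(\phi\,dz)$. The continuity assumptions of \S\ref{crit} are satisfied.

\subsection{Reduction to periodic flows.}\label{per}
Let $\cP$ be the set of pairs $(\alpha,\phi)\in\cX$ such that $\phi$ is a trigonometric polynomial and such that, in some coordinates
$$(x,y,s)\in\TT\times\TT^{d-2}\times\TT$$
obtained by a change in $GL(d,\ZZ)$, we have $\alpha=(0,0,c)$ with $c>0$, and $L=c^{-1}\int\phi\,ds$ is a nonconstant function of $x$ alone. The orbits are then the circles $w=(x,y)={\rm const}$, and their periods are $L(x)$. When we perturb a given $T\in\cP$, we work in such coordinates and divide $\alpha$ and $\phi$ by $c$, so that $c=1$.

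In view of Theorem \ref{crit}, it is enough to prove

\begin{theo}
For $d\geq3$, the set $\cP$ is dense in $\cX$ and allows selective concentration.
\end{theo}

Density is easy. Approximate $\phi$ by a trigonometric polynomial, and then $\alpha$ by a multiple of an integer vector that is orthogonal to no nonzero frequency of this polynomial. All orbits are then closed with the same period. It remains to add to $\phi$ a small multiple of $\cos2\pi x$.

For $T\in\cP$, write $\phi=L+\partial_su_0$ with a real trigonometric polynomial $u_0$. On each orbit, the functions
$$e_k=(\phi/L)^{1/2}\,e\big(k(s+u_0/L)\big),\qquad k\in\ZZ,$$
form an orthonormal basis of $L^2(ds)$, and $U^te_k=e(kt/L)e_k$. We expand $F\in H^m$ as $\sum_kF_k(w)e_k$ and call the column vectors $F_k(w)$ its \emph{harmonics}. They satisfy $F_{-k}=\overline{F_k}$. Up to scalar factors of modulus one, they depend only on the orbit and on $k$. We have
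\begin{equation}\label{spec}
\sigma_F=\int\sum_kF_k(w)F_k(w)^*\,\delta_{k/L(x)}\,dw.
\end{equation}
The invariant part of $F$ is $F_0e_0$. The function $L'$ has finitely many zeros. Hence, if $F_0=0$, the measure $\sigma_F$ has the density $\rho_F(\lambda)=\int\rho_F(\lambda,y)\,dy$, where
\begin{equation}\label{dens}
\rho_F(\lambda,y)=\sum_{(k,x):\,k=\lambda L(x)}F_k(x,y)F_k(x,y)^*\,\frac{L(x)}{|\lambda L'(x)|}.
\end{equation}
This proves (i). If $|\lambda|(\max L-\min L)>1$, the equation $k=\lambda L(x)$ has solutions, and each solution contributes a copy of $L^2(dy)$ to the spectral fiber. So the spectrum is Lebesgue with infinite multiplicity over these $\lambda$.

\subsection{Harmonics that can be selected.}\label{sel}
Fix a band $\Delta=\{a<|\lambda|<b\}$ and $m,M\geq1$. Put $C=\lceil b/a\rceil$. For $T\in\cP$ and $F=(g,f)\in H\times H^m$, define
$$\Psi_T(F)=\int\sum_{k:\ a<k/L(x)<b}\Big(|g_k(w)|^2-2M\sum_{n=1}^C|f_{nk}(w)|^2\Big)_+dw.$$
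This measures how much of $g$ is carried by harmonics on whose multiples $f$ is small. It does not depend on the choice of coordinates. By the Cauchy--Schwarz inequality,
\begin{equation}\label{lipsi}
|\Psi_T(F)-\Psi_T(\tilde F)|\leq2MC\,(\|F\|+\|\tilde F\|)\,\|F-\tilde F\|.
\end{equation}
To obtain (iii) we perturb twice. The first perturbation makes $\Psi$ large, and the second concentrates the harmonics that $\Psi$ counts. Both are instances of a single construction, which we describe next.

\subsection{Slow drift and random sums.}\label{drift}
Fix $T\in\cP$. Write $y=(y_1,y')$ with $y'\in\TT^{d-3}$; the variable $y'$ is absent when $d=3$. Put $\bar L=\int_\TT L$.

Given an integer $k_0\geq C$, a \emph{grid} consists of two finite partitions. The first divides the $x$-circle into intervals $I$, taken open, whose endpoints include $0$ and the zeros of $L'$, and such that
\begin{equation}\label{fine}
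\sup\nolimits_IL<(1+1/k_0)\inf\nolimits_IL.
\end{equation}
The second divides $\TT^{d-2}$ into cubes $Y$, which are products of intervals $[l/J,(l+1)/J)$ for some integer $J$.

We say that $F$ is \emph{simple} if $F_k=0$ for $k=0$ and for $|k|>k_0$, and if on each cell $I\times Y$ each $F_k$ is a function of $x$ alone that belongs to $C_c^\infty(I)$. Every $F$ with $F_0=0$ can be approximated by simple vectors, by taking $k_0$ large and then any sufficiently fine grid.

Let $F$ be simple. By \eqref{fine} and the monotonicity of $L$ on $I$, for each $\lambda$ and $I$ there is at most one pair $(k,x)$ with $0<|k|\leq k_0$, $x\in I$ and $k=\lambda L(x)$. We then put
$$k_I(\lambda)=k,\qquad A_I(\lambda,y)=F_k(x,y)\Big(\frac{L(x)}{|\lambda L'(x)|}\Big)^{1/2}.$$
If there is no such pair, we put $A_I(\lambda,y)=0$. The functions $A_I$ are bounded and vanish for $\lambda$ outside some band $\Delta'$, which we choose to contain $[a,Cb]$. By \eqref{dens}, $\rho_F(\lambda,y)=\sum_IA_IA_I^*$.

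Let $N$ be a multiple of $J$. A \emph{phase array} of length $N$ is a family of real random variables $\Theta_{I,i}(y')$, $0\leq i<N$, defined on a finite probability space, and depending on $y'$ only through the cube of side $1/J$ that contains it. Given an integer $q$ and real measurable functions $\beta_I=\beta_I(\lambda,s_0)$, with $s_0\in\TT$, we form the random sum
\begin{equation}\label{B}
B(\lambda)=\frac1{\sqrt N}\sum_{i=0}^{N-1}\sum_IA_I\Big(\lambda,\frac iN,y'\Big)\,e\big(k_I(\lambda)\Theta_{I,i}(y')-i\lambda q\bar L+\beta_I\big).
\end{equation}
For $F=(g,f)$ we write $B=(B_g,B_f)$. The symbol $\EE$ denotes the expectation over the array together with integration in $(s_0,y')$.

\begin{prop}
Let $F=(g,f)$ be simple and let $\delta>0$. For every sufficiently large multiple $N$ of $J$, every phase array of length $N$, and every sufficiently large $K$, there is a sequence $T_q\in\cP$ converging to $T$ with the following properties for large $q$.
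\begin{enumerate}
\item The direction of $T_q$ is $\alpha_q=\big(\frac1q,\frac1{qN},0,\dots,0,1\big)$, and its periods fill an interval of length $2K$.
\item For suitable $\beta_I$ depending on $q$, we have $\big\|\sigma_F^{T_q}-\EE(BB^*)\,d\lambda\big\|<\delta$ and
$$\Big|\Psi_{T_q}(F)-\int_a^b\EE\Big(|B_g(\lambda)|^2-2M\sum_{n=1}^C|B_f(n\lambda)|^2\Big)_+d\lambda\Big|<\delta.$$
\end{enumerate}
\end{prop}

We postpone the proof to \S\ref{last} and first derive Theorem \ref{per}, using two choices of the array. In both, $Q=2k_0+1$. If $\zeta$ is uniform on $Q^{-1}\ZZ/\ZZ$, the variables $e(k\zeta)$, $|k|\leq k_0$, are orthonormal.

\subsection{First choice of the phases: Gaussian harmonics.}\label{gauss}
Let $\Sigma_1,\dots,\Sigma_C$ be nonnegative Hermitian matrices of size $1+m$. Let $Z^n=(Z^n_g,Z^n_f)$, $1\leq n\leq C$, be independent circular complex Gaussian vectors with covariances $\Sigma_n$. Define $\gamma(\Sigma_1,\dots,\Sigma_C)$ as the expectation of
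$$\Big(|Z^1_g|^2-2M\sum_{n=1}^C|Z^n_f|^2\Big)_+.$$
The function $\gamma$ is continuous and $0\leq\gamma\leq\tr\Sigma_1$. For an integrable field $\rho(\lambda,y')$ of nonnegative matrices, put
$$\mathcal G(\rho)=\int\!\!\int_a^b\gamma\big(\rho(\lambda,y'),\rho(2\lambda,y'),\dots,\rho(C\lambda,y')\big)\,d\lambda\,dy'.$$
By dominated convergence along subsequences, $\mathcal G$ is continuous for the $L^1$ norm. We also apply it to fields that do not depend on $y'$. A \emph{resonance} of a flow $(\alpha,\phi)$ is a nonzero integer vector orthogonal to $\alpha$.

\begin{lemm}
Let $T\in\cP$, let $F=(g,f)$ have no invariant part, and let $\delta>0$. There are $T'\in\cP$ arbitrarily close to $T$ such that
$$\|\sigma'_F-\sigma_F\|<\delta,\qquad\Psi_{T'}(F)>\mathcal G(\rho_F)-\delta.$$
We can also require that the periods of $T'$ fill an interval of length greater than $1/\delta$, and that all resonances of $T'$ have length greater than $1/\delta$.
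\end{lemm}

\begin{proof}
We first choose the coordinates $y$. Let $v=(1,p,\dots,p^{d-3})$ with a large integer $p$. As $p\to\infty$, the average of $\rho_F(\lambda,y)$ along the circles of direction $v$ tends to $\rho_F(\lambda)$ in $L^1$. Indeed, this is clear for trigonometric polynomials in $y$, and averaging is a contraction. Replace $y_j$ by $y_j-v_jy_1$ for $j>1$, and put
$$\bar\rho_F(\lambda,y')=\int\rho_F(\lambda,y_1,y')\,dy_1.$$
For $p$ large, $\mathcal G(\bar\rho_F)$ is as close as we wish to $\mathcal G(\rho_F)$.

The field $\bar\rho_F\in L^1$ depends continuously on $F$. By \eqref{lip} and \eqref{lipsi}, it therefore suffices to treat a simple $F$, with $\mathcal G(\bar\rho_F)$ in place of $\mathcal G(\rho_F)$.

Take all the variables of the array independent and uniform on $Q^{-1}\ZZ/\ZZ$. Fix $\lambda\in(a,b)$, $s_0$ and $y'$. The vector
$$X=\big(B(\lambda),B(2\lambda),\dots,B(C\lambda)\big)$$
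is $N^{-1/2}$ times a sum of $N$ independent centered vectors, bounded by a constant that depends only on $F$. For a given $I$, those of the integers $k_I(n\lambda)$, $1\leq n\leq C$, that are defined are positive. They are distinct, by \eqref{fine} and $C\leq k_0$. Since $J$ divides $N$, it follows that $B(n\lambda)B(n'\lambda)^*$ has expectation $\delta_{nn'}\bar\rho_F(n\lambda,y')$, and that $B(n\lambda)B(n'\lambda)^{\sf T}$ has expectation zero.

The fourth moments of $X$ are bounded. By the central limit theorem for triangular arrays, the expectation of $(|B_g(\lambda)|^2-2M\sum_n|B_f(n\lambda)|^2)_+$ differs from
$$\gamma\big(\bar\rho_F(\lambda,y'),\dots,\bar\rho_F(C\lambda,y')\big)$$
by a quantity that tends to zero as $N\to\infty$. This convergence is uniform in $\lambda,s_0,y',q$ and the $\beta_I$. Indeed, from any sequence of such parameters we can extract a subsequence along which the covariances converge, and the central limit theorem applies along it.

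The same computation of covariances gives $\EE(BB^*)=\rho_F(\lambda)$ for all $\lambda$. Proposition \ref{drift}, with $N$, $K$ and $q$ large, now gives the two inequalities and the assertion on the periods.

Finally, in the initial coordinates, $\alpha_q=(1/q,v/(qN),1)$. A resonance $(n_x,n_y,n_s)$ satisfies
$$n_x+N^{-1}v\cdot n_y+qn_s=0.$$
If its length is less than a given constant, and if $p$, $N$ and $q$ are taken large in this order, we get successively $n_s=0$, $n_x=0$ and $n_y=0$. So all resonances are long.
\end{proof}

\subsection{Second choice of the phases: concentration.}\label{arith}

\begin{lemm}
Let $T\in\cP$, let $F=(g,f)$ live on $\Delta$, and let $\delta>0$. There are $T'\in\cP$ arbitrarily close to $T$ and a symmetric open set $E$ with $|E|<\delta$, such that
$$\sigma'_g(E)-M\|\sigma'_f-\sigma_f\|\geq2\Psi_T(F)-\delta.$$
\end{lemm}

\begin{proof}
Let $\cK(w)\subset[1,b\max L]$ be the set of those $k$ that give a positive term in $\Psi_T(F)$. Let $\cK^*(w)$ be the set of their positive multiples. Put
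$$\mu_g=2\int\sum_{k\in\cK(w)}|g_k|^2\,dw,\qquad\mu_f=2\int\sum_{k\in\cK^*(w)}|f_k|^2\,dw.$$
Since $f$ lives on $\Delta$, we have $f_{nk}(w)=0$ for $k\in\cK(w)$ and $n>C$. Hence $\mu_g-2M\mu_f\geq2\Psi_T(F)$. It is thus enough to obtain, for an arbitrary $\eps>0$,
\begin{equation}\label{want}
|E|<\eps,\qquad\sigma'_g(E)>\mu_g-\eps,\qquad\|\sigma'_f-\sigma_f\|<2\mu_f+\eps.
\end{equation}
The numbers $\mu_g$ and $\mu_f$ change little if $\cK$ is modified on a set of small measure, or if $F$ is slightly changed in norm. By \eqref{lip}, we may assume in proving \eqref{want} that $F$ is simple, that $k_0\geq b\max L$, and that $\cK(w)$ is a fixed set $\cK(I,Y)$ on each cell.

Let $R_1,\dots,R_{k_0}$ be distinct large primes. Put $R=R_1\cdots R_{k_0}$ and $N=JR$. For each cell $I\times Y$, take variables $\zeta^0$ and $\zeta^\nu_j$, where $1\leq\nu\leq k_0$ and $j\in\ZZ/R_\nu\ZZ$. All these variables, for all the cells, are independent. If $\nu\in\cK(I,Y)$, the $\zeta^\nu_j$ are uniform on $\nu^{-1}\ZZ/\ZZ$. All the others are uniform on $Q^{-1}\ZZ/\ZZ$. For $(i/N,y')\in Y$, which happens for $R$ consecutive values of $i$, set
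$$\Theta_{I,i}(y')=\zeta^0+\sum_{\nu=1}^{k_0}\zeta^\nu_{\,i\bmod R_\nu}.$$
Because of the variables $\zeta^0$, the contributions of different cells to \eqref{B} are uncorrelated. Therefore
\begin{equation}\label{BB}
\EE(BB^*)=\sum_{I,Y}\int_YA_IA_I^*(\lambda,y)\,dy\ \,D_{I,Y,k_I(\lambda)}(\lambda q\bar L),
\end{equation}
where $D_{I,Y,k}(\theta)$ is the expectation of
$$\frac1R\Big|\sum_ie(k\Theta_{I,i}-i\theta)\Big|^2,$$
the sum being taken over these $R$ values of $i$. Each $D=D_{I,Y,k}$ is a probability density on $\TT$. We examine two cases.

\smallskip
\noindent$\bullet$ {\sl The integer $|k|$ is not in $\cK^*(I,Y)$.} Then all the variables $e(k\zeta^\nu_j)$ are centered. Two distinct values $i,i'$ in the sum differ modulo some $R_\nu$. So $e(k(\Theta_{I,i}-\Theta_{I,i'}))$ has expectation zero, and $D\equiv1$.

\smallskip
\noindent$\bullet$ {\sl The integer $\nu=|k|$ is in $\cK(I,Y)$.} Then $e(k\zeta_j^\nu)=1$ for all $j$, and $e(k\Theta_{I,i})$ is periodic in $i$ with period $R'=R/R_\nu$. Hence
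$$D(\theta)=D_0(\theta)\,\mathcal F(R'\theta),\qquad\mathcal F(\theta)=\frac1{R_\nu}\Big|\sum_{l=0}^{R_\nu-1}e(l\theta)\Big|^2,$$
where $D_0$ is a trigonometric polynomial of degree less than $R'$ with mean one. The integral of $D_0$ against a function of $R'\theta$ is the mean of that function. For $0<\tau<1/2$, it follows that
$$\int_{\{\dist(R'\theta,\ZZ)<\tau\}}D(\theta)\,d\theta=\int_{-\tau}^{\tau}\mathcal F(\theta)\,d\theta.$$
The right side tends to $1$ as $R_\nu\to\infty$, since $\mathcal F$ is the Fej\'er kernel.

\smallskip
Define
$$\cO=\bigcup_{\nu\leq k_0}\big\{\theta\in\TT:\dist(\theta R/R_\nu,\ZZ)<\tau\big\},\qquad E_q=\{\lambda\in\Delta':\lambda q\bar L\in\cO\}.$$
We fix $\tau$ with $2k_0\tau|\Delta'|<\eps$. We then fix the primes, so large that Proposition \ref{drift} applies with tolerance $\eps/3$ and that $\mu_g\int_{\TT\setminus\cO}D<\eps/3$ for all the densities of the second case.

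For $h\in L^1(\RR)$ and $\chi\in L^\infty(\TT)$, the integral $\int h(\lambda)\chi(\lambda q\bar L)\,d\lambda$ tends to $\int h\int\chi$ as $q\to\infty$. In particular $|E_q|\to|\Delta'|\,|\cO|<\eps$. Apply the same fact to the finitely many terms of \eqref{BB}, after splitting them according to the value of $k_I(\lambda)$. The terms of the second case give
$$\liminf_{q\to\infty}\int_{E_q}\EE|B_g|^2\,d\lambda\geq\mu_g-\eps/3.$$
The terms of the first case are equal to the corresponding terms of $\rho_F$. For the remaining ones we use $\int|D-1|\leq2$, and obtain
$$\limsup_{q\to\infty}\big\|\EE(B_fB_f^*)\,d\lambda-\sigma_f\big\|\leq2\mu_f.$$
Proposition \ref{drift} now gives \eqref{want}, with $T'=T_q$, $E=E_q$ and $q$ large.
\end{proof}

\subsection{Proof of Theorem \ref{per}.}
Density and (i) were established in \S\ref{per}.

\medskip
\noindent{\sl Condition} (ii). Apply Lemma \ref{gauss} to $(0,f)$, with $\delta\to0$. We get flows $T'=(\alpha',\phi')$ tending to $T$, such that $\sigma'_f\to\sigma_f$ in norm. By the end of \S\ref{per}, they have Lebesgue spectrum of infinite multiplicity over $\{|\lambda|>\delta\}$.

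Let $\Pi$ denote averaging along the linear flow of direction $\alpha'$. The projection of $g$ on the invariant vectors is $\sqrt{\phi'}\;\Pi(\sqrt{\phi'}g)/\Pi\phi'$. The operator $\Pi$ keeps only the mean and the Fourier coefficients at the resonances, whose lengths tend to infinity. So $\Pi(\sqrt{\phi'}g)\to\int\sqrt\phi\,g$ in $L^2$ and $\Pi\phi'\to\int\phi$ uniformly. The projection thus tends to $\langle g,\one_T\rangle\one_T$, and (ii) follows.

\medskip
\noindent{\sl Condition} (iii). Let $T$ and $F=(g,f)$ be as in (iii). We bound $\mathcal G(\rho_F)$ from below. Put
$$r(\lambda)=\sum_{n=1}^C\tr\rho_f(n\lambda),\qquad c=\frac1{2CM^4}.$$
We have $\int_a^br\leq CM^2/2$ and $\int_a^b\rho_g\geq1/(2M^2)$. So the integral of $\rho_g$ over the set $\{\lambda\in(a,b):\rho_g\geq cr\}$ is at least $1/(4M^2)$.

Fix $\lambda$ in this set. Since $g\perp Z_T(f)$, the matrix $\rho_F(\lambda)$ is block diagonal, and $Z^1_g$ is independent of the $Z^n_f$. We have $|Z^1_g|^2\geq\rho_g(\lambda)$ with probability at least $\exp(-1)>1/3$. The sum $\sum_n|Z_f^n|^2$ is a combination of $mC$ independent exponential variables of mean one, with nonnegative coefficients whose sum is $r(\lambda)$. With probability $(1-\exp(-c/4M))^{mC}$, all these variables are at most $c/(4M)$, and then
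$$2M\sum_n|Z_f^n|^2\leq cr(\lambda)/2\leq\rho_g(\lambda)/2.$$
Consequently
$$\mathcal G(\rho_F)\geq\kappa:=\frac1{24M^2}\Big(1-\exp\Big(-\frac c{4M}\Big)\Big)^{mC},$$
and $\kappa$ depends only on $\Delta$, $m$ and $M$.

Let $\delta>0$ be small. Lemma \ref{gauss} gives $T'\in\cP$ close to $T$, with $\|\sigma'_F-\sigma_F\|<\delta$ and $\Psi_{T'}(F)>\kappa-\delta$. The vector $\tilde F=1_\Delta(U')F$ satisfies $\|\tilde F-F\|^2<\delta$. Apply Lemma \ref{arith} to $T'$ and $\tilde F$. By \eqref{lip} and \eqref{lipsi}, we obtain $T''\in\cP$ close to $T$ and a symmetric open set $E$ with $|E|<\delta$, such that
$$\sigma''_g(E)-M\|\sigma''_f-\sigma_f\|\geq2\kappa-O(\sqrt\delta).$$
The constant depends only on $M$, $C$ and $\|F\|$. For small $\delta$ this is (iii). \qed

\subsection{Proof of Proposition \ref{drift}.}\label{last}
The parameters are chosen in the following order: $N$, the array, $K$, a trigonometric polynomial $\Phi$, and $q$.

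\medskip
\noindent{\sl The flows.} Put $\eta=Ny_1-x$. For a real trigonometric polynomial $\Phi(x,y)$, define
$$u=u_0-L\Phi,\qquad\phi_q^0=L(x)+\frac K{qN}\cos2\pi\eta,\qquad\phi_q=\phi_q^0+\alpha_q\cdot\nabla u.$$
Let $T_q^0=(\alpha_q,\phi_q^0)$ and $T_q=(\alpha_q,\phi_q)$. Since $L+\partial_su=\phi$, the difference $\phi_q-\phi$ is $1/q$ times a fixed trigonometric polynomial. Hence $T_q\to T$ in $\cX$.

The functions $\eta$, $s_0=s-qx$, $y'$ and $y_1$ form a unimodular system of coordinates, in which $\alpha_q=(0,\dots,0,1/(qN))$. The orbits of both flows are closed and are labelled by $(\eta,s_0,y')$. Their period is
$$P(\eta)=qN\bar L+K\cos2\pi\eta.$$
Thus both flows belong to $\cP$ for large $q$, and (1) holds.

\medskip
\noindent{\sl A conjugacy.} The time that $T_q$ takes to go from $z$ to $z'$ along an orbit exceeds the time that $T^0_q$ takes by $u(z')-u(z)$. So the map
$$h_q(z)=(T_q^0)^{u(z)}(z)$$
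satisfies $h_q\circ T_q^t=(T_q^0)^t\circ h_q$. As $q\to\infty$, it converges in $C^1$ to the diffeomorphism $(x,y,s)\mapsto(x,y,s+u/L)$, whose Jacobian is $\phi/L$. In particular it is a diffeomorphism for large $q$.

The orthogonal operator $W_qF=(\Jac h_q)^{1/2}F\circ h_q$ intertwines the two flows and acts separately on each orbit. Hence
\begin{equation}\label{conj}
\sigma^{T_q}_F=\sigma^{T_q^0}_{W_q^{-1}F},\qquad\Psi_{T_q}(F)=\Psi_{T_q^0}(W_q^{-1}F).
\end{equation}
The operators $W_q$ converge strongly to the orthogonal operator that sends $A(w)e(ks)$ to $A(w)e(-k\Phi)e_k$. Therefore
$$W_q^{-1}F\longrightarrow F^\Phi:=\sum_kF_k(w)\,e(k\Phi(w))\,e(ks)\qquad\text{in }L^2.$$

\medskip
\noindent{\sl Choice of $\Phi$.} We parametrize the orbit $(\eta,s_0,y')$, where $\eta\in[0,1)$, by $\xi\in[0,N)$:
$$x=\xi,\qquad y_1=(\eta+\xi)/N,\qquad s=s_0+q\xi\pmod1.$$
The Haar measure becomes $N^{-1}d\xi\,d\eta\,ds_0\,dy'$. We write $\xi=i+x$, with $i$ an integer and $x\in[0,1)$.

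Divide $[0,1)$ into intervals $V_\omega$, one for each point $\omega$ of the probability space of the array, the length of $V_\omega$ being the probability of $\omega$. For $\eta\in V_\omega$ and $x\in I$, set
$$\Phi^\sharp=\Theta_{I,i}(y')(\omega)+\frac{K\xi\cos2\pi\eta}{NL(x)},\qquad F^\sharp=\sum_kF_k\Big(x,\frac iN,y'\Big)\,e(k\Phi^\sharp)\,e(ks).$$
The function $\Phi^\sharp$ is a bounded measurable function of $(x,y)$, and neither it nor $F^\sharp$ depends on $q$.

We have $y_1\in[i/N,(i+2)/N)$. So $F_k(x,y_1,y')=F_k(x,i/N,y')$ unless $N/J$ divides $i+1$. Hence $\|F^{\Phi^\sharp}-F^\sharp\|=O(N^{-1/2})$, with a constant that depends only on $F$ and the grid. This is the only condition on the size of $N$. Once the array and $K$ are fixed, we choose the trigonometric polynomial $\Phi$ so close to $\Phi^\sharp$ in measure that $\|F^\Phi-F^{\Phi^\sharp}\|$ is as small as we wish. For large $q$, the norm $\|W_q^{-1}F-F^\sharp\|$ is then as small as we wish.

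Since $F$ lives on the open set $\Delta'$ and $T_q\to T$, the mass of $\sigma_F^{T_q}$ outside $\Delta'$ tends to zero. By \eqref{conj}, \eqref{lip} and \eqref{lipsi}, it remains to prove (2) for $T_q^0$ and $F^\sharp$, with the measures restricted to $\Delta'$ and with $\delta/2$ in place of $\delta$.

\medskip
\noindent{\sl The harmonics of $F^\sharp$.} Let $\ell(\xi)=\int_0^\xi L$. The flow $T_q^0$ reaches the parameter $\xi$ at time
$$t(\xi)=q\ell(\xi)+\frac{K\xi}N\cos2\pi\eta.$$
The eigenfunctions $(qN\phi_q^0/P)^{1/2}e(jt(\xi)/P)$, $j\in\ZZ$, form an orthonormal basis of $L^2(d\xi/N)$. So, with $\lambda=j/P(\eta)$, the $j$-th harmonic of $F^\sharp$ is
\begin{multline*}
F^\sharp_j=\frac1{\sqrt{PN}}\sum_{i,k,I}e\big(k\Theta_{I,i}+ks_0-i\lambda q\bar L\big)\\
\times\sqrt q\int_IF_k\Big(x,\frac iN,y'\Big)\sqrt{\phi^0_q}\ e\Big(\Big(\frac k{L(x)}-\lambda\Big)\frac{K\xi\cos2\pi\eta}N\Big)\,e\big(q(kx-\lambda\ell(x))\big)\,dx.
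\end{multline*}
Replacing $\phi_q^0$ by $L$ changes the second line by $O(q^{-1/2})$.

We now use the stationary phase formula \cite[Theorems 7.7.1 and 7.7.5]{H}. If $\psi$ is real and smooth with $\psi''\neq0$ on $I$, and $A\in C_c^\infty(I)$, it states that
$$\sqrt q\int_IA\,e(q\psi)\,dx=\frac{A(x_0)}{|\psi''(x_0)|^{1/2}}\,e\Big(q\psi(x_0)+\frac{\sgn\psi''}8\Big)+O(q^{-1}).$$
Here $x_0$ is the critical point of $\psi$ in $I$, and the main term is omitted if there is none. The error is uniform over compact families of $\psi$ and $A$ when the supports lie in a fixed compact subset of $I$.

In our case $\psi(x)=kx-\lambda\ell(x)$ and $\psi''=-\lambda L'$. The critical point is given by $k=\lambda L(x_0)$, and at this point the factor that contains $K$ is equal to one. For fixed $N$ and $K$ we thus get, uniformly for $j/P(\eta)\in\Delta'$ and over all orbits,
\begin{equation}\label{stat}
F_j^\sharp(\eta,s_0,y')=P(\eta)^{-1/2}\Big(B\big(j/P(\eta)\big)+O(q^{-1/2})\Big).
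\end{equation}
Here $B$ is the sum \eqref{B}, evaluated at the point $\omega$ such that $\eta\in V_\omega$, with
$$\beta_I=ks_0+q\big(kx_0-\lambda\ell(x_0)\big)-\tfrac18\sgn\big(\lambda L'(x_0)\big),\qquad k=k_I(\lambda).$$
Observe that, as a function of $\lambda$, $B$ depends on $\eta$ only through $\omega$. It is bounded by a constant that depends only on $F$ and $N$.

\medskip
\noindent{\sl Distribution of the frequencies.} For an interval $V\subset[0,1)$, the measure $\int_VP(\eta)^{-1}\sum_j\delta_{j/P(\eta)}\,d\eta$ has on $\Delta'$ the density
$$w_V(\lambda)=\sum_{\eta\in V:\ \lambda P(\eta)\in\ZZ}\frac1{|\lambda P'(\eta)|}.$$
We take $q$ large enough that $P\geq1$. Then $\int_{\Delta'}w_V\leq|V|(|\Delta'|+2)$. We claim that
\begin{equation}\label{equi}
\int_{\Delta'}\big|w_V(\lambda)-|V|\big|\,d\lambda\longrightarrow0\quad\text{as }K\to\infty,\text{ uniformly in such }q.
\end{equation}
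By the preceding bound, we may assume that the closure of $V$ avoids $0$, $1/2$ and $1$. In the variable $v=\cos2\pi\eta$, the condition $\lambda P\in\ZZ$ defines an arithmetic progression of step $1/(K|\lambda|)$. So $w_V(\lambda)$ is a Riemann sum with this step for
$$\int_{\cos2\pi V}\frac{dv}{2\pi\sqrt{1-v^2}}=|V|.$$
The integrand is continuous on the closure of this interval, and $|\lambda|$ is bounded below on $\Delta'$. This proves \eqref{equi}.

Now insert \eqref{stat} into \eqref{spec} and into the definition of $\Psi$, both written for $T_q^0$. For $\Psi$, note that $nj/P\in\Delta'$ whenever $a<j/P<b$ and $n\leq C$. Up to errors that tend to zero as $q\to\infty$, we obtain the two expressions of (2), except that the probability $|V_\omega|$ of $\omega$ is replaced by $w_{V_\omega}(\lambda)$. The bound on $B$ does not depend on $K$ or $q$. By \eqref{equi}, this replacement causes an error less than $\delta/4$ when $K$ is large. We fix such a $K$, then choose $\Phi$, and finally take $q$ large. This proves the proposition, and with it Theorems \ref{per}, \ref{repa} and \ref{main}. \qed

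\begin{thebibliography}{99}

\bibitem{Ab} e.~H. el Abdalaoui, \emph{On the spectral type of some class of rank one flows}, arXiv:1205.5543.

\bibitem{AFK} F. Abdedou, B. Fayad, A. Kessi, \emph{Analytic reparametrizations of translation toral flows with countable Lebesgue spectrum}, arXiv:2208.10571.

\bibitem{AK} D.~V. Anosov, A.~B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).

\bibitem{F1} B. Fayad, \emph{Analytic mixing reparametrizations of irrational flows}, Ergodic Theory Dynam. Systems 22 (2002), 437--468.

\bibitem{F2} B. Fayad, \emph{Mixing diffeomorphisms and flows with purely singular spectra}, arXiv:math/0412172.

\bibitem{FFK} B. Fayad, G. Forni, A. Kanigowski, \emph{Lebesgue spectrum of countable multiplicity for conservative flows on the torus}, J. Amer. Math. Soc. 34 (2021), 747--813.

\bibitem{FKW} B. Fayad, A. Katok, A. Windsor, \emph{Mixed spectrum reparameterizations of linear flows on $\TT^2$}, Mosc. Math. J. 1 (2001), 521--537.

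\bibitem{FK} B. Fayad, R. Krikorian, \emph{Some questions around quasi-periodic dynamics}, Proc. ICM 2018; arXiv:1809.10375.

\bibitem{H} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer.

\bibitem{Ka} A.~B. Katok, \emph{Spectral properties of dynamical systems with an integral invariant on the torus}, Funct. Anal. Appl. 1 (1967), 296--305.

\bibitem{Ko} A.~N. Kolmogorov, \emph{The general theory of dynamical systems and classical mechanics}, Proc. ICM, Amsterdam, 1954.

\bibitem{O} OpenAI, \emph{A smooth three-torus diffeomorphism with simple Lebesgue spectrum}, preprint, September 2026, github.com/openai/math.

\bibitem{Or} D.~S. Ornstein, \emph{On the root problem in ergodic theory}, Proc. Sixth Berkeley Symp. Math. Statist. Probab., vol. II (1972), 347--356.

\bibitem{PS} R.~T. Powers, E. St\o rmer, \emph{Free states of the canonical anticommutation relations}, Comm. Math. Phys. 16 (1970), 1--33.

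\bibitem{Pr} A.~A. Prikhod'ko, \emph{On ergodic flows with simple Lebesgue spectrum}, Sb. Math. 211 (2020), 594--615.

\bibitem{Ro} V.~A. Rokhlin, \emph{Selected topics from the metric theory of dynamical systems}, Uspekhi Mat. Nauk 4 (1949), no.~2, 57--128.

\bibitem{Sh} M.~D. Shklover, \emph{Classical dynamical systems on the torus with continuous spectrum}, Izv. Vyssh. Uchebn. Zaved. Mat. (1967), no.~10, 113--124.

\bibitem{Y} J.-C. Yoccoz, \emph{Petits diviseurs en dimension 1}, Ast\'erisque 231 (1995), Appendix 1.

\end{thebibliography}

\end{document}
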